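\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\W{{\mathcal W}}
\def\M{{\mathcal M}}
\def\E{{\mathcal E}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\ve{\varepsilon}
\def\vt{\vartheta}
\def\re{\operatorname{Re}}

\title[Willmore minimizers of prescribed conformal type]
{Existence and nonexistence of Willmore minimizing tori with prescribed conformal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study tori in $\R^n$, $n\ge4$, which minimize the Willmore functional in a
prescribed conformal class. A smooth minimizer is known to exist if the infimum
is below $8\pi$, and Lamm and Sch\"atzle showed that the infimum never exceeds
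$8\pi$. We prove that for $n\ge5$ the inequality is always strict, so that every
conformal torus has a smooth embedded minimizer. For $n=4$ we prove that
existence fails on an open set of conformal classes. For fixed $a\in[0,1/2]$ and
large $b$, the torus of modulus $a+ib$ has a minimizer in $\R^4$ if and only if
$a=0$ or $a\ge1/4$. The obstruction is a balancing condition for two necks which
join a pair of round spheres.
\end{abstract}

\maketitle

\section{Introduction}

Every complex structure on a torus is given by $T_\tau=\C/(\Z+\tau\Z)$, where
$\tau=a+ib$ with $|a|\le\frac12$ and $b\ge\frac{\sqrt3}{2}$. The conformally
constrained Willmore problem asks whether the infimum
\[
\M_n(\tau)=\inf\{\W(f):\ f:T_\tau\to\R^n\mbox{ smooth conformal immersion}\}
\]
is attained. Here $\W(f)=\frac14\int|\vec H|^2\,d\mu_f$ is the Willmore energy.
By work of Kuwert and Sch\"atzle \cite{KS13}, Kuwert and Li \cite{KL12} and
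Rivi\`ere \cite{Riv14}, we have in any codimension
\begin{equation}\label{exist}
\M_n(\tau)<8\pi\quad\Longrightarrow\quad
\M_n(\tau)\mbox{ is attained by a smooth immersion.}
\end{equation}
Such a minimizer is embedded by the Li--Yau inequality \cite{LY82}. Without the
energy bound, the direct method only gives a map which may have branch points
\cite{Riv14,CL14}. The bound holds for the rectangular classes, by comparison
with the two-lobed Delaunay tori \cite{HP18}, and near the square torus some
minimizers are known explicitly \cite{LY82,NS14,HN21}.

Each $T_\tau$ is a branched double cover of a round sphere, and this map has
energy exactly $8\pi$. By perturbing it, Lamm and Sch\"atzle \cite{LS18} proved
that $\M_4(\tau)\le8\pi$ for all $\tau$. This leaves open whether, for $n\ge4$,
the double cover can always be beaten by an immersion. We show that the answer
depends on $n$.

\begin{thm}\label{main}
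The following hold for $\tau=a+ib$ as above.
\begin{itemize}
\item[{\rm(1)}] If $n\ge5$, then $\M_n(\tau)<8\pi$ for every $\tau$, and the
infimum is attained by a smooth embedding.
\item[{\rm(2)}] For every compact set $K\subset(0,\frac14)$ there is $b_0$ such
that $\M_4(\tau)=8\pi$ for $|a|\in K$ and $b\ge b_0$, and this infimum is not
attained.
\item[{\rm(3)}] There is $b_1$ such that $\M_4(\tau)<8\pi$ if $b\ge b_1$ and
either $a=0$ or $\frac14\le|a|\le\frac12$. The infimum is then attained by a
smooth embedding.
\item[{\rm(4)}] If $b_k\to\infty$ and $|a_k|\to a\in(\frac14,\frac12]$, then
\[
\M_4(\tau_k)=8\pi+\big(32\pi\cos2\pi a+o(1)\big)e^{-2\pi b_k}.
\]
\item[{\rm(5)}] In the situation of {\rm(4)}, after M\"obius transformations
and passing to a subsequence, the minimizers converge to two orthogonal planes
through the origin. The planes are joined by two necks, one at $0$ and one at
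$\infty$. After scaling by $e^{\pi b_k/2}$, preceded by an inversion for the
second neck, each neck converges to a Lagrangian catenoid, that is, a surface
congruent to $\{zw=1\}\subset\C^2$.
\end{itemize}
\end{thm}

The convergence in (5) is made precise in \eqref{collar} and \eqref{cat}. We do
not determine all $\tau$ with $\M_4(\tau)<8\pi$; Proposition \ref{criterion}
gives an explicit sufficient condition.

The proofs of (2), (4) and (5) build on the method by which Kuwert and Li
\cite{KL18} analysed Willmore minimizers of small isoperimetric ratio. One
locates a neck at a circle of least size, uses the bound $8\pi$ to see that it is
asymptotically minimal, and extracts a balancing condition from an inversion and
the flux through the neck. For degenerating surfaces in $\R^3$ with energy
tending to $8\pi$, the bubble trees were recently classified by Scharrer,
Schlierf and West \cite{SSW26}. In higher codimension there are more necks,
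namely the minimal annuli of Hoffman and Osserman \cite{HO80}, whose flux is
normal to both ends. We show that a twist $a\ne0$ forces the ends to be
transversal. In $\R^4$ no direction is then left for the flux, and the remaining
interaction of the two necks has the sign of $\cos2\pi a$.

For (1) and (3) we perturb the double cover, as in \cite{LS18}, but keep track of
the second variation. The perturbations come from support functions of minimal
surfaces, a device due to Montiel and Ros \cite{MR91} and Ejiri and Kotani
\cite{EK93}. Convex duality then reduces the problem to an inequality for the
Hessian of the Green function of a flat torus. This Hessian was studied in a
different context by Lin and Wang \cite{LW10}.

\section{Bubble Limits of Long Tori with Energy at most $8\pi$}

In this section and the next we consider smooth conformal immersions
$f_k:T_{\tau_k}\to\R^4$ with
\begin{equation}\label{ass}
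\W(f_k)\le8\pi,\qquad b_k\to\infty,\qquad a_k\mbox{ convergent}.
\end{equation}
We omit the index $k$ and pass to subsequences freely. Constants $C$ do not
depend on $k$. The dot denotes the complex bilinear product on $\C^4$. Put
\[
\zeta=t+i\theta=-2\pi iz,\qquad l=\frac{\pi b}{2},\qquad
\lambda=e^{-l},\qquad\vt=2\pi a .
\]
Then $f$ is a map on the cylinder $\R\times\S^1$ with period $4l-i\vt$. An
interval also stands for the part of the cylinder above it, and $w^*(t)$ is the
mean of a function $w$ over $\{t\}\times\S^1$. For $w$ on the torus we have
\begin{equation}\label{green}
w-w^*=G*\Delta w,\qquad G(\zeta)=\frac1{2\pi}\log\big|1-e^{-|t|+i\theta}\big|.
\end{equation}
Let $e^{2u}|d\zeta|^2$ be the induced metric, and let $h=e^u|\vec H|$. Then
$|\Delta f|\le h|\nabla f|$ and $\W(f,U)=\frac14\int_Uh^2$. By the Liouville
equation and Gau\ss--Bonnet, the $L^1$ norm of $\Delta u$ over a period is at
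most $\frac12\int|A|^2d\mu\le16\pi$.

Let $I(x)=x/|x|^2$. Quantities belonging to $\tilde f=I\circ f$ carry a tilde.
If $f$ misses the origin, then $\tilde h=e^u|\vec H+4f^\perp/|f|^2|$ and
\begin{equation}\label{logf}
\Delta\log|f|=e^{2u}\Big(\frac{\vec H\cdot f}{|f|^2}
+2\frac{|f^\perp|^2}{|f|^4}\Big)=\frac18(\tilde h^2-h^2).
\end{equation}
For $\Phi(t)=\int_0^{2\pi}\partial_t\log|f|\,d\theta$ this gives the following
form of the monotonicity formula \cite{Sim93}:
\begin{equation}\label{mono}
\W(f,[t_1,t_2])=\W(\tilde f,[t_1,t_2])+2\Phi(t_1)-2\Phi(t_2).
\end{equation}

We use two local estimates. First, if $\int|A|^2d\mu$ is small on a disc $D$,
then $u$ differs from a harmonic function by a uniformly bounded one
\cite{MS95,Hel02,KL12}. Hence for any constant $\kappa$
\begin{equation}\label{helein}
\|u-\kappa\|_{L^\infty(\frac12D)}\le C\big(1+\|u-\kappa\|_{L^1(D)}\big).
\end{equation}
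Second, let $|\Delta w|\le h_1|\nabla w|+h_2|w|+F$ on $\Omega$, where $h_1$ is
small in $L^2$ or bounded in $L^4$, and $h_2$ is bounded in $L^2$. Since
$W^{2,4/3}\subset W^{1,4}\subset C^0$, standard $L^p$ theory gives for
$\Omega'\subset\subset\Omega$
\begin{equation}\label{interior}
\|w\|_{W^{2,4/3}(\Omega')}\le C\big(\|w\|_{L^1(\Omega)}+\|F\|_{L^{4/3}(\Omega)}\big).
\end{equation}

\begin{lem}\label{neck}
Let $u^*$ attain its minimum at $t=0$. After a translation of $\R^4$, the map $f$
misses the origin, and if $R\to\infty$ slowly enough, then
\[
\Phi(\pm R)\to\pm2\pi,\qquad\W(\tilde f,[R,4l-R])\to0 .
\]
Moreover, the distance from the minimum points of $\tilde u^*$ to $4l\Z$ tends to
infinity.
\end{lem}

\begin{proof}
Scale so that $u^*(0)=0$. We have $|(u^*)'|\le C$, and by \eqref{green} the
function $u-u^*$ is bounded in $L^1$ on intervals of length one. The measures
$|A|^2d\mu$ converge locally to a finite measure. By \eqref{helein}, $u$ is
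locally bounded away from a finite set. After a translation, which we may choose
so that $f$ misses the origin, $f$ converges away from this set weakly in
$W^{2,2}_{loc}$ to a conformal immersion $F$ with $\int|A_F|^2d\mu_F<\infty$. Its
conformal factor $U$ satisfies $U^*\ge0$ and $|U-U^*|\le C$ for large $|t|$.
Since $(U^*)'$ has finite variation, it has a limit $m\ge0$ as $t\to\infty$.

Let $s_j\to\infty$. Up to translations, a subsequence of
$e^{-U^*(s_j)}F(s_j+\cdot)$ converges weakly in $W^{2,2}_{loc}$ to a conformal
immersion with $A=0$. This is a holomorphic map $g$ to a plane, with
$\log|g'|-mt$ bounded. Thus $g'$ is a multiple of $e^{m\zeta}$. As $g$ is single
valued, $m$ is a nonzero integer, so $m\ge1$. Integrating, we get
$|F|\le Ce^{U^*}$ for large $t$. Therefore no translations are needed, and the
limit satisfies $|g|=Ce^{mt}$. It follows that $\Phi_F(t)\to2\pi m$ and
$\tilde U^*(t)\to-\infty$ as $t\to\infty$. The end $t\to-\infty$ is treated in
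the same way, with an integer $m'\ge1$.

For $R\to\infty$ slowly, \eqref{mono} now gives
\[
8\pi\ge\W(f,[R,4l-R])=\W(\tilde f,[R,4l-R])+4\pi(m+m')+o(1).
\]
Hence $m=m'=1$, and the first two claims follow. The last one holds because
$\tilde u^*$ is uniformly Lipschitz, converges to $\tilde U^*$ for large $|t|$,
and $\tilde U^*\to-\infty$ at both ends.
\end{proof}

We split the torus into $Z=[-l,l]$ and its complement, which we describe by
\[
\hat f(\zeta)=\tilde f(2l-\zeta-i\vt/2),\qquad\zeta\in Z .
\]
The relation between $f$ and $\hat f$ is symmetric. Near the two boundary circles
we use $f^\pm(\zeta)=f(\pm(l+\zeta))$. By periodicity
\begin{equation}\label{hat}
\hat f^\pm(\zeta)=I\big(f^\pm(-\zeta-i\vt/2)\big).
\end{equation}

\begin{lem}\label{bubbles}
After a M\"obius transformation and a shift in $t$, we have
\begin{gather}
\eta^2:=\W(f,Z)+\W(\hat f,Z)\to0,\label{eta}\\
\W(f)=\eta^2+2\Phi(l)-2\Phi(-l),\label{energy}\\
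f^\pm\to\re(v_\pm e^\zeta),\quad\hat f^\pm\to\re(\hat v_\pm e^\zeta)\quad
\mbox{in }W^{2,4/3}_{loc}(\R\times\S^1).\label{collar}
\end{gather}
Here $v_\pm\in\C^4$ satisfy $v_\pm\cdot v_\pm=0$ and $|v_\pm|^2=2$, and
$\hat v_\pm=e^{i\vt/2}\bar v_\pm$.
\end{lem}

\begin{proof}
Apply Lemma \ref{neck} to $f$, and then to $\tilde f$ at a minimum point
$t_1\in[0,4l]$ of $\tilde u^*$. The second step translates $\tilde f$, and we
redefine $f=I\circ\tilde f$ accordingly. With $R\to\infty$ and
$R=o(\min(t_1,4l-t_1))$, we obtain
\[
\W(\tilde f,[R,4l-R])\to0,\qquad\W(f,[t_1-4l+R,t_1-R])\to0,
\]
as well as $\Phi(t_1\mp R)\to\pm2\pi$. By \eqref{mono} the function
$\rho=(\log|f|)^*$ has slope $1+o(1)$ on $[R,t_1-R]$ and slope $-1+o(1)$ on
$[t_1-4l+R,-R]$. Elsewhere its slope is bounded. Since $\rho$ is periodic, we get
$t_1=2l+o(l)$ and $\rho(t)-\rho(0)=|t|+o(l)$ on $[-2l,2l]$. After a shift by
$o(l)$ and a dilation we may thus assume $\rho(\pm l)=0$. This gives \eqref{eta},
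and \eqref{energy} is a case of \eqref{mono}.

On $[l/2,3l/2]$ both $h$ and $\tilde h$ tend to zero in $L^2$. By \eqref{green},
\eqref{logf} and Jensen's inequality, $\log|f^+|\to t$ in $L^1_{loc}$ and $f^+$
is bounded in $L^1_{loc}$. By \eqref{interior}, $f^+$ is bounded in
$W^{2,4/3}_{loc}$. Then $\Delta f^+\to0$ in $L^{4/3}_{loc}$, so $f^+$ converges
strongly to a harmonic, weakly conformal map $F$ with $|F|=e^t$. From
$2|\nabla F|^2=\Delta|F|^2=4|F|^2$ we get $|F_t|=|F|$. As $F\cdot F_t=|F|^2$, it
follows that $F_t=F$, whence $F=\re(v_+e^\zeta)$. The same argument applies to
$f^-$, and \eqref{hat} gives the limits of $\hat f^\pm$.
\end{proof}

\section{Estimates for the Necks}

All statements about $f$ in this section also hold for $\hat f$. For a function
$w$ on $Z$ we put
\[
[w](t)=\|w\|_{W^{2,4/3}(Z\cap[t-\frac12,t+\frac12])},\qquad
\omega(t)=e^{\frac34(|t|-l)} .
\]
If $w$ is harmonic and $w^*=0$, then its Fourier expansion shows that
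\begin{equation}\label{harm}
[w](t)\le C\lambda\big(e^{t}[w](l)+e^{-t}[w](-l)\big).
\end{equation}
We call $c=(f^*)'(0)\in\R^4$ the flux of the neck.

\begin{lem}\label{decomp}
On $Z$ we have $f=f^*(0)+ct+f_0+f_1$, where $f_0$ is harmonic, $f_0^*=0$, and
\[
[f_0](t)\le C\lambda e^{|t|},\qquad[f_1](t)\le C\eta\,\omega(t),\qquad
|c|\le C\lambda+C\eta\lambda^{3/4}.
\]
\end{lem}

\begin{proof}
Let $N=\sup_t\omega(t)^{-1}\|\nabla f\|_{L^4(Z\cap[t-\frac12,t+\frac12])}$, and
define
\[
f_1=G*(1_Z\Delta f)+\int_0^t(t-s)(\Delta f)^*(s)\,ds .
\]
We have $|\Delta f|\le h|\nabla f|$ and $\|h\|_{L^2(Z)}\le2\eta$, and $G$ decays
like $e^{-|t|}$. Hence $[f_1]\le C\eta N\omega$. The remainder $f_0$ is the part
of $f-f_1$ with mean zero. By \eqref{collar} and \eqref{harm} it satisfies
$[f_0](t)\le C(1+\eta N)\lambda e^{|t|}$. Conformality gives $|f_t|=|f_\theta|$,
and so $|c|\le2|\nabla(f_0+f_1)|$ pointwise. Near $t=0$ this yields
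$|c|\le C\lambda+C\eta N\lambda^{3/4}$. Altogether $N\le C+C\eta N$, so $N\le C$.
\end{proof}

Since $f^*(\pm l)\to0$, the lemma shows that $f^*(0)\to0$. Thus $f\to0$ uniformly
on $\{t=0\}$, and $f|_Z$ is bounded with bounded area. For small
$x,x'\in\R^4$, compose $f$ with the M\"obius transformation
$p\mapsto I(I(p-x)-x')$. The resulting pair $(f^*(0),\hat f^*(0))$, as a function
of $(x,x')$, converges uniformly near the origin to a smooth map
$-(x,x')+O(|x|^2|x'|)$. By degree theory it has a zero which tends to the origin.
We can therefore assume
\[
f^*(0)=\hat f^*(0)=0 .
\]
This change preserves \eqref{eta} and \eqref{collar}, hence Lemma \ref{decomp}.
It preserves \eqref{energy} by continuity, even if the surface now passes through
$0$ or $\infty$.

Let $P_\pm$ be a plane through the origin which minimizes
$\|\Pi_\pm f^\pm\|_{L^2([-1,1])}$, where $\Pi_\pm$ is the orthogonal projection
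onto $P_\pm^\perp$. We replace $v_\pm$ by null vectors with $|v_\pm|^2=2$ which
converge to the old ones, and whose real and imaginary parts span $P_\pm$. We keep
the relation $\hat v_\pm=e^{i\vt/2}\bar v_\pm$. With $g_\pm=\bar v_\pm\cdot f$
and $y_\pm=\Pi_\pm f$ we have $f=\re(v_\pm g_\pm)+y_\pm$, and conformality reads
\begin{equation}\label{conf}
(v_\pm\cdot f_\zeta)\,\partial_\zeta g_\pm
=-\partial_\zeta y_\pm\cdot\partial_\zeta y_\pm .
\end{equation}
The principal angles between the tangent plane and $P_\pm$ have sines at most
$e^{-u}|\nabla y_\pm|$. Therefore
\begin{equation}\label{tilt}
|v_\pm\cdot\Delta f|\le h|\nabla y_\pm|,\qquad
e^u|f^\perp|\le|\nabla f||y_\pm|+|f||\nabla y_\pm| .
\end{equation}
Put $\gamma=|\Pi_+v_-|=|\Pi_-v_+|\le\sqrt2$. All errors will be measured by
\[
\delta=\eta+\lambda^2\gamma+l(|c|+|\hat c|)
+\sum_\pm\|\Pi_\pm f^\pm\|_{L^2([-1,1])} .
\]
Note that $\delta\to0$. Also $\delta>0$. Otherwise $\Pi_+f$ and $\Pi_+\hat f$
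would be harmonic on $Z$ and vanish near $t=l$, and $f$ would immerse the torus
into the sphere $P_+\cup\{\infty\}$.

\begin{lem}\label{estimates}
We have
\begin{equation}\label{ycollar}
\|\Pi_\pm f^\pm\|_{W^{2,4/3}([-\frac12,\frac12])}\le C\delta,
\end{equation}
and for $|t|\le l$
\begin{align}
\big[f-ct-\lambda\re(v_+e^\zeta+v_-e^{-\zeta})\big](t)
&\le C\eta\,\omega(t)+o(1)\lambda e^{|t|},\label{full}\\
\big[\Pi_\pm\big(f-ct-\lambda\re(v_\mp e^{\mp\zeta})\big)\big](t)
&\le C\delta\,\omega(t)+o(\gamma)\lambda e^{\mp t}.\label{normal}
\end{align}
\end{lem}

\begin{proof}
Consider the upper sign. On $[l-1,l+1]$ the function $|f|$ is bounded above and
below, $\nabla f$ is bounded in $L^4$, and $\min(h,\tilde h)$ has $L^2$ norm at
most $2\eta$. Moreover $|h-\tilde h|\le Ce^u|f^\perp|$. By \eqref{tilt},
\[
|\Delta y_+|\le h|\nabla f|\le|\nabla f|\min(h,\tilde h)
+C|\nabla f||\nabla y_+|+C|\nabla f|^2|y_+| .
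\]
Now \eqref{interior} gives \eqref{ycollar}.

The function $w=f_0-\lambda\re(v_+e^\zeta+v_-e^{-\zeta})$ satisfies
$[w](\pm l)\to0$, so \eqref{harm} gives \eqref{full}. Next let
$w=\Pi_+(f_0-\lambda\re(v_-e^{-\zeta}))$. By \eqref{ycollar} we have
$[w](l)\le C\delta$. Near $t=-l$ we write
$\Pi_+f=\re(g_-\Pi_+v_-)+\Pi_+y_-$ and use $[g_--\lambda e^{-\zeta}](-l)\to0$.
This gives $[w](-l)\le C\delta+o(\gamma)$, and \eqref{normal} follows from
\eqref{harm}.
\end{proof}

The next lemma is the balancing condition. It is the only place where we need the
ambient dimension to be four.

\begin{lem}\label{flux}
If $\lim e^{i\vt}\ne1$, then $l(|c|+|\hat c|)=o(\delta)$.
\end{lem}

\begin{proof}
Assume instead that $\delta\le Cl(|c|+|\hat c|)$ along a subsequence. Lemma
\ref{decomp} gives first $\eta\le Cl\lambda^{3/4}$, and then
$|c|+|\hat c|\le C\lambda$. Put
\[
\mu=\gamma+|v_+\cdot v_-|^{1/2}+\lambda^{-1}(|c|+|\hat c|).
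\]
Then $0<\mu\le C$ and $\delta\le Cl\lambda\mu$. By \eqref{normal}, the $L^2$ norm
of $\nabla y_+$ on $Z\cap[t-\frac12,t+\frac12]$ is at most
$C\lambda\mu(l+e^{-t})$. For $j=0,1$ we consider the moments
\[
J_j(t)=(e^{j\zeta}\,v_+\cdot f_\zeta)^*(t),\qquad
J_j'=\tfrac12(e^{j\zeta}\,v_+\cdot\Delta f)^* .
\]
From \eqref{tilt} and $\|h\|_{L^2(Z)}\le2\delta$ we get
\begin{equation}\label{moments}
\mathop{\rm osc}_{[0,l]}J_0\le Cl^2\lambda\mu\delta,\qquad
\mathop{\rm osc}_{[-l,l/4]}J_1\le Cle^{l/4}\lambda\mu\delta=o(\lambda\mu^2).
\end{equation}
We evaluate the moments on suitable circles. By Fubini's theorem and the
embedding $W^{1,4/3}(\S^1)\subset C^0$, each interval of length $\frac12$ in $Z$
contains a circle on which \eqref{ycollar}--\eqref{normal} give uniform bounds
for the gradients.

On such a circle near $t=l$ we have $|\partial_\zeta g_+|\ge1/C$ and
$|\nabla y_+|\le C\delta$, so $|J_0|\le C\delta^2$ by \eqref{conf}. Since
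$2J_0(0)=v_+\cdot c$, we conclude, using also the symmetry $\zeta\mapsto-\zeta$,
that
\begin{equation}\label{perp}
|v_+\cdot c|+|v_-\cdot c|\le Cl^2\lambda\mu\delta=o(\lambda\mu^2).
\end{equation}

On such a circle near $t=l/4$ we have
$\partial_\zeta g_+=\lambda e^\zeta(1+o(1))$ by \eqref{full}, and
$\partial_\zeta y_+=\frac12c+o(\lambda\mu)$ by \eqref{normal} and \eqref{perp}.
Hence \eqref{conf} gives $J_1=-|c|^2/(4\lambda)+o(\lambda\mu^2)$. On such a
circle near $t=-l$ we have $\partial_\zeta g_-=-\lambda e^{-\zeta}(1+o(1))$ and
$v_-\cdot f_\zeta=O(\delta^2)$. In the identity
\[
v_+\cdot f_\zeta=\tfrac12(v_+\cdot v_-)\partial_\zeta g_-
+\tfrac12(v_+\cdot\bar v_-)(v_-\cdot f_\zeta)+\Pi_-v_+\cdot\partial_\zeta y_-
\]
the last two terms are therefore $O(\delta^2+\gamma\delta)=o(\mu^2)$. Thus
$J_1=-\frac\lambda2v_+\cdot v_-+o(\lambda\mu^2)$ on this circle. Comparing the two
values by \eqref{moments}, and repeating the argument for $\hat f$, we find
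\[
2\lambda^2\,v_+\cdot v_-=|c|^2+o(\lambda^2\mu^2),\qquad
2\lambda^2e^{i\vt}\,\overline{v_+\cdot v_-}=|\hat c|^2+o(\lambda^2\mu^2).
\]
As $\lim e^{i\vt}\ne1$, this forces $|c|+|\hat c|=o(\lambda\mu)$ and
$v_+\cdot v_-=o(\mu^2)$. Consequently $\gamma/\mu\to1$.

The vector $p=\Pi_+v_-$ has length $\gamma$, and $v_-\cdot v_-=0$ gives
\[
p\cdot p=-(v_+\cdot v_-)(\bar v_+\cdot v_-)=o(\gamma^2).
\]
So the real and imaginary parts of $\sqrt2\,p/\gamma$ are almost orthonormal.
Because $\dim P_+^\perp=2$, they form a basis of $P_+^\perp$. With \eqref{perp}
we obtain
\[
\gamma|c|\le C\big(|p\cdot c|+|v_+\cdot c|\big)
\le C\big(|v_-\cdot c|+|v_+\cdot c|\big)\le Cl^2\lambda\mu\delta .
\]
The same holds for $\hat c$. Hence
$l(|c|+|\hat c|)\le Cl^3\lambda\delta=o(\delta)$, a contradiction.
\end{proof}

\section{Construction of Tori with Energy below $8\pi$}

In this section $\tau$ is fixed. Let $\Gamma=\Z+\tau\Z$. We work on
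$T=\C/2\Gamma$, which is conformal to $T_\tau$. Let $\wp$ be the Weierstrass
function of $\Gamma$, and put
\[
(z_1,z_2,z_3)=\big(\tfrac12,\tfrac\tau2,\tfrac{1+\tau}2\big),\qquad
e_j=\wp(z_j),\qquad d_j=\prod_{m\ne j}(e_j-e_m).
\]
The functions $\wp_j=\sqrt{\wp-e_j}=z^{-1}-\frac12e_jz+\dots$ are odd and
meromorphic on $T$. Under translations by $\Gamma$ they are multiplied by the
three nontrivial characters $\chi_j$ of $\Gamma/2\Gamma$. We recall the identities
\begin{gather}
\wp_j'=-\prod_{m\ne j}\wp_m,\qquad
\wp_j'''=3\wp\wp_j'+\tfrac32\wp'\wp_j,\qquad
3(\wp^2-e_j^2)=\tfrac12\wp''-d_j,\label{ident}\\
\wp(z+z_j)=e_j+\frac{d_j}{\wp(z)-e_j}.\label{add}
\end{gather}
By Legendre's relation there is $s\in\C$ such that
\begin{equation}\label{legendre}
(\wp+s)\,dz+\frac\pi b\,d\bar z\quad\mbox{is exact on }(\C\setminus\Gamma)/\Gamma.
\end{equation}

The map $\Psi=(d_j^{-1/2}\wp_j)_{j=1,2,3}$ satisfies $\Psi\cdot\Psi=0$ and
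$\Psi'\cdot\Psi'=1$, by Lagrange interpolation. Let $\nu$ be the real unit vector
orthogonal to $\Psi$, with the sign chosen so that
\begin{equation}\label{nu}
\Psi'=\kappa\Psi+\nu,\qquad\kappa=\partial_z\log|\Psi|^2 .
\end{equation}
Then $\nu_z=-\bar\Psi/|\Psi|^2$. Thus $\nu:T\to\S^2$ is an even conformal map with
simple branch points at the four points of $\Gamma/2\Gamma$, and it has degree
two. Let $\Delta_\nu$ and $\mu_\nu$ belong to the pulled back metric.

We call $w:T\to\R^{n-2}$ \emph{admissible} if it is smooth and odd, and if
$w_z\cdot w_z=0$ and $w_z\ne0$ at the four branch points. For smooth odd $w$ we
put
\[
Q(w)=\int_T\Delta_\nu w\cdot(\Delta_\nu w+2w)\,d\mu_\nu .
\]

\begin{lem}\label{second}
If $w$ is admissible, then
$\M_n(\tau)\le8\pi+\frac14\ve^2Q(w)+o(\ve^2)$ as $\ve\to0$.
\end{lem}

\begin{proof}
Let $F=(\nu,\ve w)$ and $f=F/|F|:T\to\S^n$. Denote by $r$ the distance to the
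branch points. The function $w_z\cdot w_z$ is even about each of them and
vanishes there. Hence
\[
C^{-1}(r^2+\ve^2)\le|f_z|^2\le C(r^2+\ve^2),\qquad|f_z\cdot f_z|\le C\ve^2r^2 .
\]
So $f$ is an immersion with Beltrami coefficient $O(\ve^2)$. Its area agrees with
its Dirichlet energy up to $O(\ve^4)$, and therefore equals
\[
8\pi+\frac{\ve^2}{2}\int_T\big(|\nabla w|^2-2|w|^2\big)\,d\mu_\nu+O(\ve^4).
\]
The normal space of $f$ in $\S^n$ is the orthogonal complement of $F$ and its
first derivatives. Since $\Delta\nu=-|\nabla\nu|^2\nu$ in the flat coordinate, we
have
\[
(\Delta F)^\perp=\big(0,\ve(\Delta w+|\nabla\nu|^2w)\big)^\perp=O(\ve r).
\]
The mean curvature $\vec H$ of $f$ in $\S^n$ thus satisfies
\[
|\vec H|\,|f_z|\le C\frac{|(\Delta F)^\perp|}{|f_z|}
+C\frac{|f_z\cdot f_z|}{|f_z|^3}\le C\ve .
\]
Away from the branch points $\vec H/\ve\to(0,\Delta_\nu w+2w)$. The Willmore
energy of a stereographic image of $f$ is $\int(1+\frac14|\vec H|^2)\,d\mu_f$. By
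dominated convergence it equals $8\pi+\frac14\ve^2Q(w)+o(\ve^2)$.

It remains to adjust the conformal class. For $\tau'$ near $\tau$, transplant $w$
to the torus of modulus $\tau'$, using a smooth family of diffeomorphisms which
are translations near the branch points. We used the oddness of $w$ only near
these points, so the estimates above hold uniformly in $\tau'$. The modulus of
the resulting immersion depends continuously on $\tau'$ and equals
$\tau'+O(\ve^2)$. By Brouwer's theorem it equals $\tau$ for some
$\tau'=\tau+O(\ve^2)$.
\end{proof}

An admissible map to $\R^2=\C$ is obtained by cutting off the local coordinate at
each branch point. This recovers the bound $\M_4(\tau)\le8\pi$ of \cite{LS18}. To
make $Q$ negative we use the following explicit functions. Since $|z\Psi|^2$ is a
smooth positive function of $z^2$ near $z=0$, we can write
$\kappa=-z^{-1}-\kappa_0z+O(|z|^3)$ with $\kappa_0\in\C$ and a smooth remainder.

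\begin{lem}\label{families}
For $j\in\{1,2,3\}$ and $\beta\in\C$ put
\begin{equation}\label{alphaxi}
\alpha=\frac{s+e_j}{d_j}\,\beta+\frac{\pi}{b|d_j|}\,\bar\beta,\qquad
\xi=(\kappa_0-e_j)\alpha+\beta .
\end{equation}
There is a smooth odd function $w:T\to\R$ with character $\chi_j$ such that
\[
w=\re(\xi z)+O(|z|^3),\qquad Q(w)=16\pi\re(\alpha\xi).
\]
\end{lem}

\begin{proof}
Let $\varphi=(\beta-3\alpha(\wp+e_j))\wp_j$. The function $\varphi\Psi$ is even,
so it has no residues. For $m\ne j$ the form $\varphi\wp_m\,dz$ has a nontrivial
character. Since translations act trivially on $H^1(T)$, this form is exact. By
\eqref{ident},
\[
\varphi\wp_j=-\tfrac12\alpha\wp''+\alpha d_j+\beta(\wp-e_j).
\]
By \eqref{legendre}, the real part of $d_j^{-1/2}\varphi\wp_j\,dz$ is exact
provided that
\[
d_j^{-1/2}\big(\alpha d_j-\beta(s+e_j)\big)=\frac\pi b\,\overline{d_j^{-1/2}\beta},
\]
and this is our definition of $\alpha$. Hence $\re(\varphi\Psi\,dz)$ has an odd
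primitive $X$ on the punctured torus. The components $X_m$ and $\nu_m$ have the
characters $\chi_j\chi_m$ and $\chi_m$. So $U=X\cdot\nu$ is odd and has character
$\chi_j$. From $X_z\cdot\nu=0$ and $X_{\bar z}\cdot\nu_z=0$ we get
$\Delta_\nu U+2U=0$.

Near $z=0$ write $X=\re Y$ with $Y$ odd and meromorphic, and put
$\psi=Y\cdot\Psi$. Then $\psi'=Y\cdot\Psi'$ and $\psi''=Y\cdot\Psi''$. By
\eqref{nu} and \eqref{ident},
\[
U=\re(\psi'-\kappa\psi),\qquad
\psi'''-3\wp\psi'-\tfrac32\wp'\psi=-\varphi .
\]
The last operator maps $z^m$ to $(m^2-1)(m-3)z^{m-3}+O(z^{m+1})$. The function
$\psi$ is even, and
$\varphi=-3\alpha z^{-3}+(\beta-\frac32\alpha e_j)z^{-1}+O(z)$. It follows that
$\psi=\alpha+\frac13(\beta-\frac32\alpha e_j)z^2+O(z^4)$, and so
\[
U=\re\Big(\frac\alpha z+\big(\kappa_0\alpha+\beta-\tfrac32\alpha e_j\big)z\Big)
+O(|z|^3)
\]
with a smooth remainder. Thus $w=U-V$, where $V=\re(\alpha\wp_j)$, is smooth and
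has the stated expansion. As $V$ is harmonic, $\Delta_\nu w+2w=-2V$. In Green's
formula the four branch points contribute equally, and we get
\[
Q(w)=-2\int_TV\Delta w
=8\lim_{r\to0}\int_{|z|=r}(V\partial_rw-w\,\partial_rV)\,ds
=16\pi\re(\alpha\xi).\qedhere
\]
\end{proof}

Let $\D=\{z\in\C/\Gamma:|\wp(z)+s|\le\pi/b\}$. This is the set where the Green
function of $\C/\Gamma$ has semidefinite Hessian.

\begin{pro}\label{criterion}
Let $J\subset\{1,2,3\}$ have two or three elements. Assume that there is no $z$
with $z+z_j\in\D$ for all $j\in J$. Then $\M_{2+|J|}(\tau)<8\pi$.
\end{pro}

\begin{proof}
Let $\mathcal K\subset\C\times\R$ be the convex cone of all finite sums of vectors
$(\xi^2,\re(\alpha\xi))$, with $\alpha,\xi$ as in \eqref{alphaxi}, $j\in J$ and
$\beta\in\C$. We claim that $(0,-1)\in\mathcal K$. Otherwise the separation
theorem gives $(\Lambda,\Lambda_0)\in\C\times[0,\infty)$, not both zero, such that
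\begin{equation}\label{sep}
\re(\xi L)\ge0\quad\mbox{for all }j\in J,\ \beta\in\C,\qquad\mbox{where }
L=\Lambda\xi+\Lambda_0\alpha .
\end{equation}
Fix $j\in J$, and regard $\alpha,\xi,L$ as real linear functions of $\beta$.
Suppose that $\det L>0$, and write $\xi=m_1L+m_2\bar L$ with $m_1,m_2\in\C$. By
\eqref{sep} we have $\re m_2\ge|m_1|$. On the other hand
\[
-m_2\det L\;d\beta\wedge d\bar\beta=d\xi\wedge dL
=\Lambda_0\,d\xi\wedge d\alpha=\frac{\pi\Lambda_0}{b|d_j|}\,d\beta\wedge d\bar\beta .
\]
Hence $m_2\le0$, so that $\xi\equiv0$. This contradicts $d\xi\wedge d\alpha\ne0$.
Therefore $\det L\le0$.

Choose $z$ with $\wp(z)=\kappa_0+\Lambda_0/\Lambda\in\C\cup\{\infty\}$. Note that
$z$ does not depend on $j$. We have $\wp(z)\ne e_j$, since otherwise
$L=\Lambda\beta$ would have positive determinant. By \eqref{add}, $L$ is a nonzero
complex multiple of
\[
\alpha+\frac{\beta}{\wp(z)-e_j}
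=\frac{\wp(z+z_j)+s}{d_j}\,\beta+\frac{\pi}{b|d_j|}\,\bar\beta .
\]
Thus $\det L\le0$ means that $z+z_j\in\D$. As this holds for all $j\in J$, we have
a contradiction, and the claim is proved.

Write $(0,-1)$ as a sum with the least possible number of terms. The terms
belonging to the index $j$ enter linearly through the positive semidefinite real
$2\times2$ matrix $S_j=\sum\beta\otimes\beta$, so their number is the rank $r_j$
of $S_j$. If $\sum_j\frac12r_j(r_j+1)>3$, we could move the $S_j$ along a line,
keeping their ranges and the sum $(0,-1)$ fixed, until a rank drops. Hence
$\sum_j\frac12r_j(r_j+1)\le3$, which implies $\sum_jr_j\le|J|$.

Take the corresponding functions from Lemma \ref{families} as the components of
$w:T\to\R^{|J|}$, adding zero components if necessary. Then $Q(w)=-16\pi$. At
$z=0$ we have $4w_z\cdot w_z=\sum\xi^2=0$, and not all $\xi$ vanish. At the other
branch points the components only change by signs. So $w$ is admissible, and
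Lemma \ref{second} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (1) and (3)]
By Lemma \ref{hessian} in the appendix, Proposition \ref{criterion} always applies
with $J=\{1,2,3\}$. For large $b$ it applies with $J=\{2,3\}$ if
$\frac14\le|a|\le\frac12$, and with $J=\{1,2\}$ if $a=0$. Since $\M_n$ is
nonincreasing in $n$, the assertions follow from \eqref{exist}.
\end{proof}

\section{Asymptotics of the Energy}

We return to the notation of Sections 2 and 3. For a vector valued function $\phi$
on the cylinder, put $\mathcal L\phi=\Delta\phi+\phi$ and
\begin{align*}
\B_\phi(t)&=\int_0^{2\pi}\big(|\phi_\theta|^2-|\phi|^2-|\phi_t|^2\big)\,d\theta,\\
\E(\phi)&=\frac14\int_{t<0}|\mathcal L\phi+2\phi_t|^2
+\frac14\int_{t>0}|\mathcal L\phi-2\phi_t|^2+\B_\phi(0).
\end{align*}
This will be the energy excess of one of the two spheres, when $e^t\phi$ is its
normal displacement. For a complex vector $B$ let
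\[
\phi_B=\re\big(Be^{-i\theta}(e^{-2t}+e^{-i\vt}e^{2t})\big).
\]

\begin{lem}\label{linear}
Let $\phi=\phi_B+\psi$, where $|\psi|\le Ce^{|t|/4}$, and assume that the two
integrals in $\E(\phi)$ are finite. Then
\[
\E(\phi)=8\pi|B|^2\cos\vt
+\int_{\R\times\S^1}\Big(\frac14|\mathcal L\psi|^2+|\psi_t|^2\Big).
\]
\end{lem}

\begin{proof}
The two integrals are finite for $\phi_B$, hence for $\psi$. On the Fourier mode
$e^{im\theta}$ we have $\mathcal L\pm2\partial_t=(\partial_t\pm1)^2-m^2$. For
$|m|\ne1$ all characteristic roots have modulus at least one. By the growth bound,
the sum of these modes of $\psi$ belongs to $W^{2,2}(\R\times\S^1)$. For $|m|=1$
the operator is $(\partial_t\pm2)\partial_t$, and these modes of $\psi_t$ belong to
$W^{1,2}(\R\times\S^1)$. Thus $\B_\psi$ is integrable. Using
$\B_\psi'=-2\int\mathcal L\psi\cdot\psi_t\,d\theta$, we see that $\E(\psi)$ equals
the integral in the statement.

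On the modes $|m|=1$ we can write $\E$ in terms of $\chi=\phi_t$ as
\[
\frac14\int_{t<0}|\chi_t+2\chi|^2+\frac14\int_{t>0}|\chi_t-2\chi|^2
-\int_{t=0}|\chi|^2 .
\]
Integration by parts shows that the mixed term of $\psi_t$ with $e^{\pm2t}$
vanishes. For $\phi=A_1(\theta)e^{-2t}+A_2(\theta)e^{2t}$ the value is
$8\int A_1\cdot A_2\,d\theta$. Hence $\E(\phi_B)=8\pi|B|^2\cos\vt$.
\end{proof}

\begin{pro}\label{lower}
Assume \eqref{ass} and $\lim e^{i\vt}\ne1$. Then $\lim\cos\vt\le0$, and for a
subsequence
\[
\delta\le C\lambda^2\gamma,\qquad
\W(f)\ge8\pi+\big(16\pi\cos\vt+o(1)\big)\gamma^2\lambda^4 .
\]
\end{pro}

\begin{proof}
By Lemma \ref{estimates}, the functions $e^{-t}\Pi_\pm f^\pm/\delta$ are locally
bounded in $W^{2,4/3}$ for $t\le\frac12$. By the same lemma for $\hat f$ and by
\eqref{hat}, so are the functions $e^t\Pi_\pm I(f^\pm)/\delta$ for
$t\ge-\frac12$. As $|f^\pm|\to e^t$, both converge weakly, and locally uniformly,
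to restrictions of one function $\phi_\pm$. Let
$B_\pm=\lim\lambda^2\Pi_\pm v_\mp/\delta$. By Lemma \ref{flux}, the terms $ct$
and $\hat ct$ disappear in the limit. Thus \eqref{normal}, \eqref{hat} and the
relation $\hat v_\pm=e^{i\vt/2}\bar v_\pm$ give
\[
|\phi_\pm-\phi_{B_\pm}|\le Ce^{|t|/4}.
\]
Here and in the other formulas for limits, $\vt$ stands for its limit.

The conformal factor $e^u$ of $f^\pm$ converges to $e^t$ in $L^4_{loc}$, and
$e^{-t}\Delta(e^t\phi)=\mathcal L\phi+2\phi_t$. So on $t<0$ the functions
$\Pi_\pm(e^u\vec H)/\delta$ converge weakly in $L^2$ to
$\mathcal L\phi_\pm+2\partial_t\phi_\pm$. The analogous statement holds for the
inverted surface on $t>0$. By lower semicontinuity
\begin{equation}\label{lsc}
\lim\frac{\eta^2}{\delta^2}\ge\sum_\pm\big(\E(\phi_\pm)-\B_{\phi_\pm}(0)\big).
\end{equation}

We next expand $\Phi(l)$. Write $g=\bar v_+\cdot f^+$, $y=\Pi_+f^+$ and
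$\phi=\phi_+$. For a subsequence and almost every $t\in(-\frac12,0)$, we have
$g\to e^\zeta$ and $g_\zeta\to e^\zeta$ uniformly on $\{t\}\times\S^1$, and
$\nabla y/\delta\to\nabla(e^t\phi)$ in $L^2$ of this circle. We use
$\partial_t\log|g|=\partial_\theta\arg g+2\re(g_{\bar\zeta}/g)$ and \eqref{conf}
to compute
\begin{align*}
\Phi(l+t)-2\pi&=\int_0^{2\pi}\Big(-2\re\frac{y_\zeta\cdot y_\zeta}{g_\zeta\,\bar g}
+\frac12\partial_t\log\Big(1+\frac{|y|^2}{|g|^2}\Big)\Big)d\theta\\
&=\tfrac12\delta^2\B_\phi(t)+o(\delta^2).
\end{align*}
On $[l-\frac12,l]$ the $L^4$ norm of $e^u|f^\perp|$ is at most $C\delta$, by
\eqref{tilt} and \eqref{ycollar}. So \eqref{logf} gives
$|\Phi(l+t)-\Phi(l)|\le C|t|^{1/4}\delta^2$. Since $\phi\in W^{2,2}_{loc}$, the
function $\B_\phi$ is continuous, and the expansion also holds at $t=0$. We treat
$-\Phi(-l)$ in the same way. From \eqref{energy} and \eqref{lsc} we obtain
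\begin{equation}\label{expansion}
0\ge\lim\frac{\W(f)-8\pi}{\delta^2}
=\lim\frac{\eta^2}{\delta^2}+\sum_\pm\B_{\phi_\pm}(0)\ge\sum_\pm\E(\phi_\pm).
\end{equation}

Note that $|B_\pm|=\lim\lambda^2\gamma/\delta$. Suppose that this limit is zero.
By Lemma \ref{linear} and \eqref{expansion} we then have
$\partial_t\phi_\pm=\mathcal L\phi_\pm=0$. So $e^t\phi_\pm$ is a real linear
function of $e^\zeta$, and $\B_{\phi_\pm}=0$. By \eqref{expansion} again,
$\eta=o(\delta)$. Tilting $P_\pm$ by $\delta$ times this linear function gives a
plane from which $f^\pm$ has distance $o(\delta)$ in $L^2([-1,1])$. By the choice
of $P_\pm$, the same is true for $P_\pm$. Now all terms in the definition of
$\delta$ are $o(\delta)$, which is absurd.

Therefore $B_\pm\ne0$. The assertions follow from \eqref{expansion} and
Lemma \ref{linear}.
\end{proof}

\begin{lem}\label{upper}
As $b\to\infty$ we have $\M_4(\tau)\le8\pi+(32\pi\cos\vt+o(1))\lambda^4$,
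uniformly in $a$.
\end{lem}

\begin{proof}
Let $v_\pm$ be null vectors with $|v_\pm|^2=2$ which span orthogonal planes. With
$w_\pm=\lambda e^{\pm\zeta}$, define on $Z$
\[
F=\re\sum_\pm\big(v_\pm w_\pm+\lambda^2e^{-i\vt}v_\mp|w_\pm|^2\bar w_\pm\big).
\]
Define $\hat F$ by the same formula, with $\hat v_\pm=e^{i\vt/2}\bar v_\pm$ in
place of $v_\pm$. Locally smoothly on the cylinder we have
\[
F^\pm=\re(v_\pm e^\zeta)+\lambda^2e^t\phi_{v_\mp}+O(\lambda^8)
=I\big(\hat F^\pm(-\zeta-i\vt/2)\big)+O(\lambda^4).
\]
After changing $\hat F$ by $O(\lambda^4)$ near $\partial Z$ with a cutoff function,
the two maps therefore define an immersion $f$ of $T_\tau$ with $f=F$ and
$\hat f=\hat F$ on $Z$. Its Beltrami coefficient is $O(\lambda^2)$.

The map $\re\sum v_\pm w_\pm$ is minimal, with conformal factor
$r=(|w_+|^2+|w_-|^2)^{1/2}$. The correction and its derivatives are
$O(\lambda^2r^3)$. Hence $r|\vec H_F|\le C\lambda^2r^2$, and likewise for $\hat F$.
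By dominated convergence
\[
\W(F,Z)+\W(\hat F,Z)
=\lambda^4\sum_\pm\big(\E(\phi_{v_\mp})-\B_{\phi_{v_\mp}}(0)\big)+o(\lambda^4).
\]
Identity \eqref{energy} holds in any parametrization, if we read $\pm\Phi(\pm l)$
as the integral of the outer conormal derivative of $\log|f|$. For the normal graph
$\lambda^2e^t\phi$ at $t=0$, this integral is
\[
\int_0^{2\pi}\Big(1+\frac{\lambda^4}2\big(|\phi_\theta|^2-|\phi+\phi_t|^2\big)
+\lambda^4\phi\cdot\phi_t\Big)d\theta=2\pi+\frac{\lambda^4}2\B_\phi(0),
\]
up to $o(\lambda^4)$. By Lemma \ref{linear} with $|B|^2=2$ we get
$\W(f)=8\pi+(32\pi\cos\vt+o(1))\lambda^4$.

The modulus of $f$ depends continuously on $\tau$. It has hyperbolic distance
$O(\lambda^2)$, hence Euclidean distance $O(l\lambda^2)$, from $\tau$. By
Brouwer's theorem we reach the prescribed class after changing $\tau$ by
$O(l\lambda^2)$. This does not affect the expansion.
\end{proof}

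\begin{proof}[Proof of Theorem \ref{main}, (2), (4) and (5)]
For $|a|\in K$ the number $\cos\vt$ lies in a compact subset of $(0,1)$. By
Proposition \ref{lower}, every conformal immersion $T_\tau\to\R^4$ then has
$\W>8\pi$ once $b$ is large. Since $\M_4(\tau)\le8\pi$, this proves (2).

In the situation of (4), minimizers exist for large $k$ and satisfy \eqref{ass}.
We have $\gamma^2\le2$, $\lim\cos\vt<0$ and $\lambda^4=e^{-2\pi b}$. So Proposition
\ref{lower} and Lemma \ref{upper} give (4), and they also show that
$\gamma^2\to2$. This means that the two limit planes in \eqref{collar} are
orthogonal. Finally $\delta\le C\lambda^2$, and \eqref{full} yields
\begin{equation}\label{cat}
\lambda^{-1}f\to\re(v_+e^\zeta+v_-e^{-\zeta}),\qquad
\lambda^{-1}\hat f\to\re(\hat v_+e^\zeta+\hat v_-e^{-\zeta})
\end{equation}
in $W^{2,4/3}_{loc}(\R\times\S^1)$, where $v_\pm,\hat v_\pm$ denote the limit
vectors. Both limits are Lagrangian catenoids, which proves (5).
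\end{proof}

\section{Appendix}

Here we prove the properties of the set $\D$ which were used in Section 4.

\begin{lem}\label{hessian}
Let $b\ge\sqrt3/2$ and $z\in\C/\Gamma$.
\begin{itemize}
\item[{\rm(a)}] The points $z+z_1$, $z+z_2$, $z+z_3$ do not all lie in $\D$.
\item[{\rm(b)}] If $b\ge b_1$ and $\cos2\pi a\le0$, then $z$ and $z+z_1$ do not both
lie in $\D$.
\item[{\rm(c)}] If $b\ge b_1$ and $a=0$, then $z$ and $z+z_3$ do not both lie in
$\D$.
\end{itemize}
Here $b_1$ is a universal constant.
\end{lem}

\begin{proof}
Put $q=e^{2\pi i\tau}$, so that $|q|\le0.00434$, and let
\[
F(z)=\sum_{m\in\Z}\frac{q^me^{2\pi iz}}{(1-q^me^{2\pi iz})^2}.
\]
The elliptic functions $-4\pi^2F$ and $\wp+s+\pi/b$ have the same principal part.
Both have mean zero along horizontal lines without poles, the second one by
\eqref{legendre}. So they are equal, and $z\in\D$ if and only if
\begin{equation}\label{disc}
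\re F(z)+2\pi b|F(z)|^2\le0 .
\end{equation}
This says that $F(z)$ lies in the disc with diameter $[-\frac1{2\pi b},0]$. In
particular $|F(z)|\le0.184$. The values $F_j=F(z_j)$ are
\[
F_1=-\frac14-2\sum_{m\ge1}\frac{q^m}{(1+q^m)^2},\qquad
F_{2,3}=2\sum_{m\ge1}\frac{m(\pm q^{1/2})^m}{1-q^m}=:\sigma\pm\varrho .
\]
Estimating the tails by geometric series, we find
\[
F_1=-\tfrac14(1+\ve_1),\qquad\sigma=4q(1+\ve_2),\qquad\varrho=2q^{1/2}(1+\ve_3),
\]
where $|\ve_1|\le0.04$, $|\ve_2|\le0.01$, $|\ve_3|\le0.02$ and $\ve_j=O(q)$. Hence
the number $E=F_2+F_3-F_2F_3/F_1$ satisfies
\begin{equation}\label{E}
|E|\le10|q|,\qquad E=-8q+O(q^2).
\end{equation}
The addition formula \eqref{add} becomes
\begin{equation}\label{addF}
(F(z)-F_j)(F(z+z_j)-F_j)=\prod_{m\ne j}(F_m-F_j).
\end{equation}

Suppose that $z,z+z_1\in\D$. Put $x=F(z)$, $x'=F(z+z_1)$ and $S=|x|^2+|x'|^2$. By
\eqref{addF} with $j=1$,
\begin{equation}\label{sum}
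x+x'=E+xx'/F_1 .
\end{equation}
We add the inequalities \eqref{disc} for the two points. Since $2\pi b\ge5.4$ and
$|xx'/F_1|\le2.1\,S$, we obtain
\begin{equation}\label{S}
3.3\,S\le-\re E .
\end{equation}
If $\re q\le0$, then \eqref{E} and \eqref{S} give $S=O(|q|^2)$. Keeping the factor
$2\pi b-2.1$ in place of $3.3$, we even get $S=o(|q|^2)$ as $b\to\infty$. Then
$E=o(|q|)$ by \eqref{sum}, contradicting \eqref{E}. This proves (b).

If (a) fails, we can rename the three points as $z$, $z+z_1$ and $z+z_2$. Put
$x''=F(z+z_2)$. We apply \eqref{addF} with $j=2$ to $x,x''$, and with $j=3$ to
$x',x''$. Subtracting the two equations gives
\[
(x''-\sigma)(x-x')=\varrho\,(x+x'+2x''-4F_1).
\]
By \eqref{E} and \eqref{S} we have
$|x\pm x'|\le\sqrt{2S}\le2.5|q|^{1/2}\le0.17$. So the left hand side has modulus
at most $0.21\cdot2.5\,|q|^{1/2}<0.6\,|q|^{1/2}$. The right hand side has modulus
at least $1.96\,(0.96-0.37-0.17)|q|^{1/2}>0.8\,|q|^{1/2}$. This contradiction
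proves (a).

For (c) let $q>0$ be small, and suppose that $x=F(z)$ and $x'=F(z+z_3)$ lie in the
disc \eqref{disc}. The real number $F_3=-(2+o(1))q^{1/2}$ lies in this disc as
well. By \eqref{addF}, the product $(x-F_3)(x'-F_3)$ is real and equals
$-(1+o(1))q^{1/2}$. Thus $x$ and $\overline{x'}$ lie on opposite rays from $F_3$.
By the intersecting chords theorem,
\[
|x-F_3|\,|x'-F_3|\le\frac{|F_3|}{2\pi b}=o(q^{1/2}),
\]
which is a contradiction for large $b$.
\end{proof}

\begin{thebibliography}{SSW26}

\bibitem[CL14]{CL14} J. Chen, Y. Li, Bubble tree of branched conformal mappings and
applications to the Willmore functional, Amer. J. Math. 136 (2014).

\bibitem[EK93]{EK93} N. Ejiri, M. Kotani, Index and flat ends of minimal surfaces,
Tokyo J. Math. 16 (1993).

\bibitem[Hel02]{Hel02} F. H\'elein, \emph{Harmonic Maps, Conservation Laws and Moving
Frames}, 2nd ed., Cambridge University Press, 2002.

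\bibitem[HN21]{HN21} L. Heller, C. B. Ndiaye, First explicit constrained Willmore
minimizers of non-rectangular conformal class, Adv. Math. 386 (2021).

\bibitem[HP18]{HP18} L. Heller, F. Pedit, Towards a constrained Willmore conjecture,
in: \emph{Willmore Energy and Willmore Conjecture}, CRC Press, 2018.

\bibitem[HO80]{HO80} D. Hoffman, R. Osserman, The geometry of the generalized Gauss
map, Mem. Amer. Math. Soc. 28 (1980), no. 236.

\bibitem[KL12]{KL12} E. Kuwert, Y. Li, $W^{2,2}$-conformal immersions of a closed
Riemann surface into $\R^n$, Comm. Anal. Geom. 20 (2012).

\bibitem[KL18]{KL18} E. Kuwert, Y. Li, Asymptotics of Willmore minimizers with
prescribed small isoperimetric ratio, SIAM J. Math. Anal. 50 (2018).

\bibitem[KS13]{KS13} E. Kuwert, R. Sch\"atzle, Minimizers of the Willmore functional
under fixed conformal class, J. Differential Geom. 93 (2013).

\bibitem[LS18]{LS18} T. Lamm, R. Sch\"atzle, Conformal Willmore tori in $\R^4$,
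J. Reine Angew. Math. 742 (2018).

\bibitem[LY82]{LY82} P. Li, S.-T. Yau, A new conformal invariant and its applications
to the Willmore conjecture and the first eigenvalue of compact surfaces,
Invent. Math. 69 (1982).

\bibitem[LW10]{LW10} C.-S. Lin, C.-L. Wang, Elliptic functions, Green functions and
the mean field equations on tori, Ann. of Math. 172 (2010).

\bibitem[MR91]{MR91} S. Montiel, A. Ros, Schr\"odinger operators associated to a
holomorphic map, in: Lecture Notes in Math. 1481, Springer, 1991.

\bibitem[MS95]{MS95} S. M\"uller, V. \v Sver\'ak, On surfaces of finite total
curvature, J. Differential Geom. 42 (1995).

\bibitem[NS14]{NS14} C. B. Ndiaye, R. Sch\"atzle, Explicit conformally constrained
Willmore minimizers in arbitrary codimension, Calc. Var. Partial Differential
Equations 51 (2014).

\bibitem[Riv14]{Riv14} T. Rivi\`ere, Variational principles for immersed surfaces with
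$L^2$-bounded second fundamental form, J. Reine Angew. Math. 695 (2014).

\bibitem[SSW26]{SSW26} C. Scharrer, M. Schlierf, A. West, Bubble classification of
immersions at the boundary of the moduli space with $8\pi$ Willmore energy,
arXiv:2604.05932.

\bibitem[Sim93]{Sim93} L. Simon, Existence of surfaces minimizing the Willmore
functional, Comm. Anal. Geom. 1 (1993).

\end{thebibliography}

\end{document}
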